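\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\X}{{\cal X}}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\E}{{\cal E}}
\newcommand{\G}{{\cal G}}
\newcommand{\Hq}{{\cal H}}
\newcommand{\Ex}{{\cal S}}
\newcommand{\V}{{\cal V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\head}[1]{\vspace{.18in}\noindent{\bf #1}}
\newcommand{\pf}{\vspace{.1in}{\bf Proof.} }

\begin{document}

\title{{\bf Ergodicity of Point Vortices over Generic Topography
and Relaxation to Most Probable Flows}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\small\noindent
The ergodic hypothesis underlying the statistical equilibrium theory of
coherent structures is proved for like-signed point vortices in barotropic
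quasi-geostrophic flow over generic rough topography. The dynamics is
deterministic, autonomous and Hamiltonian. For a residual set of
topographic streamfunctions in $W^{1,p}$, $2<p<\infty$, on a doubly periodic
domain, and for every number $N\ge2$ of vortices with positive rational
circulations, the time average of an observable along almost every orbit
equals its microcanonical average over the connected component of the energy
surface containing the orbit. For the same topographies, a gas of identical
vortices sampled from any smooth positive macrostate of nonminimal energy
relaxes to equilibrium: as $N\to\infty$, with probability tending to one, it
spends all but a vanishing fraction of its time near the maximum entropy flows
having that energy. No concavity of the entropy or equivalence of ensembles is
assumed. The mechanism is the temporary capture of single vortices by small
seamounts.
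\end{abstract}

%==========================================================================
\section{Introduction}

\noindent
Two-dimensional and geostrophic turbulence organizes itself into large
vortices and jets. Since Onsager \cite{Onsager}, these structures have been
explained as the most probable states compatible with the conserved
quantities. The explanation has a static part and a dynamical part. The static
part asserts that the overwhelming majority of microstates of a given energy
resemble a maximum entropy flow. The dynamical part, the ergodic hypothesis,
asserts that the fluid samples those microstates fairly.

The static part is well developed. For point vortices it goes back to Joyce
and Montgomery \cite{JM}, and rigorous versions are given in
\cite{ES,CLMP,KL}. For lattice models of quasi-geostrophic flow over
topography, Ellis, Haven and Turkington \cite{EHT} derive the maximum entropy
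principles by large deviation methods. They show that the microcanonical
ensemble contains equilibria which the canonical ensemble misses, and they
analyze the stability of these equilibria. Ergodicity enters their theory as a
postulate, whose proof they regard as generally infeasible.

The evidence on that postulate is largely negative. Khanin \cite{Khanin} found
sets of positive measure filled with quasi-periodic motions of planar point
vortices, and the computations of Weiss and McWilliams \cite{WM} indicate
nonergodicity in a periodic domain. Generic smooth Hamiltonians are not ergodic
\cite{MM}. Generic volume-preserving homeomorphisms are ergodic \cite{OU}, but
the perturbations used to prove this act arbitrarily on phase space and do not
produce fluid motions. Stochastic vortex dynamics preserving the
microcanonical ensemble have been constructed \cite{AGM}. Recent genericity
theorems for the Euler equations concern the growth of vorticity gradients
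\cite{AS} and well-posedness \cite{Galeati}, rather than time averages. We know
of no earlier deterministic system of many vortices for which ergodicity, or
relaxation from a general macrostate, has been proved.

In this paper we prove both. We add no noise, forcing or dissipation, and we
leave the interaction between vortices unchanged. We vary only the bottom
topography, a single function of two variables, which serves for all $N$ at
once. For generic topography, every invariant set of the $N$-vortex dynamics is,
up to a null set, a union of connected components of energy surfaces
(Theorem 3). As $N\to\infty$, a gas released from a nonequilibrium macrostate
spends almost all of its time near the microcanonical most probable flows
(Theorem 4).

The scope of these results should be stated plainly. They concern like-signed
point vortices in a doubly periodic domain. They do not settle the case of a
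flat bottom or of bounded, continuously distributed potential vorticity. The
word generic is meant in the sense of Baire, and the generic topography is
rough: the velocity it induces lies in $L^p$, while its height is only a
distribution. In view of KAM theory, some roughness is to be expected. Smooth
topographies that are ergodic to any prescribed accuracy are nevertheless open
and dense in the same norm (Theorem 2). The limit of infinite time precedes
the limit $N\to\infty$, and we obtain no relaxation rate.

The physical mechanism is simple. A small, steep seamount carries a region of
closed streamlines, which grows when the ambient current slackens. A passing
vortex may then be captured, and it is held while the other vortices move on,
until the current regains its former speed. Capture of this kind is classical
in adiabatic theory \cite{Neishtadt}. We analyze it for a random field of
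seamounts by deleting the capturing seamount and excluding earlier encounters
with it, in the spirit of Gallavotti's treatment of the Lorentz gas
\cite{Gallavotti}. A semicontinuity argument, of the type used by Halmos
\cite{Halmos} and Bochi \cite{Bochi}, reduces the problem to orbits that undergo
a single capture.

Section 2 sets up the dynamics and the two kinds of average. Section 3 contains
the main estimate, on capture. Ergodicity is deduced in Section 4, and
relaxation in Section 5.

%==========================================================================
\section{Formulation of the model}

\noindent{\bf 2.1 Point vortices over topography.}
Let $\X=\R^2/\Z^2$ and $\nabla^\perp=(\partial_2,-\partial_1)$. The barotropic
quasi-geostrophic equations are
\[
\partial_tQ+\nabla^\perp\psi\cdot\nabla Q=0,\qquad
Q=-\Delta\psi+r^{-2}\psi+b ,
\]
where $r\in(0,\infty]$ is the deformation radius and $b$ is the topography. For
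$r=\infty$ the second equation holds modulo constants. Let $G$ be the Green
function of $-\Delta+r^{-2}$. Then $\psi=G*Q+h$, where $h=-G*b$ is the
{\em topographic streamfunction}. We fix $p\in(2,\infty)$ and let $h$ range over
$W^{1,p}(\X)\subset C(\X)$. Convergence of topographies refers to this space
unless another is named.

The function $G$ is even and bounded below, and it is analytic away from $0$.
The sum $G+\frac1{2\pi}\log|x|$ is continuous near $0$, and
$|\nabla^kG|\le C|x|^{-k}$ for $k=1,2$. Away from $0$ the Hessian $G''$ has
positive trace, and so it never vanishes. Its determinant is negative near $0$,
and so it vanishes only on a proper analytic subset.

For $Q=\sum_{j=1}^N\Gamma_j\delta_{z_j}$, with $N\ge2$ and $\Gamma_j>0$, the
equations of motion are
\begin{equation}\label{motion}
\dot z_j=U_j(z)\doteq\nabla^\perp\psi_j(z_j),\qquad
\psi_j(x)=\sum_{i\ne j}\Gamma_iG(x-z_i)+h(x).
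\end{equation}
The phase space $\Omega$ consists of the configurations of distinct points in
$\X^N$. For smooth $h$ the flow $\Phi^h_t$ preserves Lebesgue measure $\mu$ and
the energy
\[
H_h(z)=\sum_{i<j}\Gamma_i\Gamma_jG(z_i-z_j)+\sum_j\Gamma_jh(z_j),
\]
whose sublevel sets are compact in $\Omega$. For any vector $k\ne0$, the
function $k\cdot U_j$ is nonconstant and analytic in $z_i$, $i\ne j$. Hence
$\{k\cdot U_j=0\}$ is a null set.

We write $X_j=U_j\cdot\nabla_{z_j}$ for the vector field that moves vortex $j$
alone; these fields are also used in \cite{AGM}. The full field is
$X=\sum X_j$, and $Y_j=X-X_j$ is the field in which vortex $j$ is held fixed.
All of these fields preserve $\mu$ and $H_h$.

\head{2.2 Rough topography.}
A {\em flow} for $h\in W^{1,p}$ is a measurable group of $\mu$-preserving maps
almost all of whose orbits are absolutely continuous, collision-free solutions
of (\ref{motion}). Generic topographies have a unique flow. The argument is
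that of Lions \cite{Lions}; see also \cite{Galeati}.

\head{Lemma 1.} {\em There is a dense $G_\delta$ set
$\G_0\subset W^{1,p}$, containing $C^\infty$, such that each $h\in\G_0$ has a
unique flow $\Phi^h$, and this flow conserves $H_h$. If $h$ is smooth and
$h'\to h$ in $\G_0$, then $\Phi^{h'}\to\Phi^h$ in measure, uniformly on bounded
time intervals. For smooth $h'\to h$ the same convergence holds for the flows
of $Y_j$.}

\pf Let $h$ be smooth, let $M\subset\Omega$ be compact, and let $z'(t)$ be an
orbit of any flow for $h'$, starting at $z\in M$. As long as its distance $d(t)$
from $\Phi^h_tz$ is small,
$|\dot d|\le Cd+\sum_j|\nabla(h'-h)(z_j')|$. The last term has mean
$N\|\nabla(h'-h)\|_1$ at every time. By Gronwall's inequality, for small $\eta$,
\begin{equation}\label{stability}
\mu\{z\in M:\ \sup\nolimits_{|t|\le T}d(t)>\eta\}\le
C(h,M,T)\,\eta^{-1}\|\nabla(h'-h)\|_1 .
\end{equation}
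The same proof applies to $Y_j$.

For each smooth $h$ and each integer $m$, choose an open ball about $h$ in which
every flow stays within $1/m$ of $\Phi^h$ for $|t|\le m$, outside a set of
measure $1/m$. Let $\G_0$ be the intersection over $m$ of the unions of these
balls. If $h\in\G_0$, the flows of smooth approximations to $h$ are Cauchy in
measure. Their limit preserves $\mu$ and $H_h$ and has the group property. It
solves (\ref{motion}), because the vector fields converge in $L^1_{\rm loc}$ and
the maps preserve measure. By (\ref{stability}), any flow for $h$ equals this
limit. \hfill$\Box$

\head{2.3 Time averages and microcanonical averages.}
For $h\in\G_0$ and $g\in L^2(\mu)$, let
$\A^h_Tg=T^{-1}\int_0^Tg\circ\Phi^h_t\,dt$. By the ergodic theorem, $\A^h_Tg$
converges almost everywhere and in $L^2$ to $P_hg$, where $P_h$ is the
orthogonal projection onto the invariant functions.

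No orbit can leave a connected component of its energy surface, and so the
ergodic hypothesis must be formulated componentwise. Let $R_h$ be the
conditional expectation with respect to the $\sigma$-algebra generated by the
connected components of the open shells $\{e_1<H_h<e_2\}$. On a regular energy
surface, $R_hg(z)$ is the average of $g$, with the usual weight
$|\nabla H_h|^{-1}$, over the component containing $z$. We call $R_hg$ the
{\em microcanonical average}. Since components of shells are invariant,
\begin{equation}\label{defect}
\|P_hg-R_hg\|^2=\|P_hg\|^2-\|R_hg\|^2
\end{equation}
in the norm of $L^2(\mu)$. The ergodic hypothesis is the assertion that
$P_h=R_h$.

\head{Lemma 2.} {\em If $h$ is smooth and $h'\to h$ in $\G_0$, then}
\[
\limsup\|P_{h'}g\|\le\|P_hg\|,\qquad \liminf\|R_{h'}g\|\ge\|R_hg\| .
\]

\pf For each $T$ we have $\|P_{h'}g\|\le\|\A_T^{h'}g\|\to\|\A^h_Tg\|$, which gives
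the first claim. Let $K$ be a component of $\{e_1<H_h<e_2\}$, and suppose that
$|H_{h'}-H_h|\le\epsilon$. The union of those components of
$\{e_1+\epsilon<H_{h'}<e_2-\epsilon\}$ that meet $K$ is contained in $K$, and it
contains $K\cap\{e_1+2\epsilon<H_h<e_2-2\epsilon\}$. Thus each function in the
range of $R_h$ is a limit of functions in the ranges of $R_{h'}$, which gives
the second claim. \hfill$\Box$

%==========================================================================
\section{Capture by small seamounts}

\noindent{\bf 3.1 Robust observables.}
Let $h$ be smooth, and let $\varphi\in C_c(\Omega)$ satisfy $|\varphi|\le1$. We
call $\varphi$ {\em $\epsilon$-robust at $h$} if
\begin{equation}\label{robust}
\int|\varphi\circ\Phi^{h'}_t-\varphi|\,d\mu\le\epsilon
\qquad\mbox{for all }t\in\R
\end{equation}
and for all smooth $h'$ in some neighborhood of $h$, however small. The goal of
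this section is to show that such an observable is nearly unchanged by the
capture and release of a vortex.

Fix an index $j$ and a matrix $A\in SL_2(\R)$, which will determine the
elliptical shape of the seamounts. Write $Y^t$ for the flow of $Y=Y_j$, and set
$s(z)=|AU_j(z)|$. Let $\Ex(h)$ be the set of pairs $(z,\rho)$ with $\rho>s(z)$
for which $s(Y^tz)$ reaches the value $\rho$ in both time directions, with
nonzero derivative at the first such times $t^-<0<t^+$. Put $z^\pm=Y^{t^\pm}z$.
These will be the states at capture and at release. The set $\Ex(h)$ is open,
and $t^\pm$ are continuous on it. By Sard's theorem, the condition on the
derivative excludes only a null set of $\rho$ for each $z$.

\head{Theorem 1.} {\em Given $j$, $A$ and positive numbers $E_0,S,B$, there is a
constant $C$ with the following property. If $h$ is smooth,
$\|h\|_{W^{1,p}}\le B$, $\varphi$ is $\epsilon$-robust at $h$, and
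$\eta\ge\epsilon>0$, then the set
\begin{equation}\label{jumpset}
\{(z,\rho)\in\Ex(h):\ H_h(z)<E_0,\ \ t^+-t^-<S,\ \
|\varphi(z^+)-\varphi(z^-)|>\eta\}
\end{equation}
has measure $m\le C(\epsilon/\eta)^{1/3}$ with respect to $d\mu\,d\rho$.}
\vspace{.1in}

It is essential that $C$ depends neither on the higher derivatives of $h$ nor on
the modulus of continuity of $\varphi$. In this section $C$ denotes constants of
this kind, whereas $C_h$ and the constants implied by $O(\cdot)$ may depend on
$h$ and $\varphi$.

The area-preserving change of variable $x\mapsto Ax$ reduces us to the case
$A=I$. It changes the period lattice and the kernel $G$ by a linear map, which
affects only constants. We write $M_k=\{H_h<E_0+k\}$. On $M_4$ the vortices are
separated by a distance at least $1/C$.

\head{3.2 A random field of seamounts.}
We use three parameters $\Lambda,\delta,L$, where $\Lambda$, $1/\delta$ and $1/L$
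are integers. First $\Lambda$ is taken large, then $\delta$ small, and finally
$L\to0$. The symbol $o(1)$ refers to the last limit. Set
\[
\ell=\delta L,\qquad \theta=\delta^2/\Lambda,\qquad t_*=20\,\ell/\Lambda .
\]
We always assume that $\Lambda\delta\le1$ and that $|U_i|\le\Lambda/100$ on $M_4$.

Divide the torus into $L^{-2}$ cells similar to the period cell. Independently
of the others, each cell is empty with probability $1/2$. Otherwise it contains
one center $c$, uniformly distributed over the concentric cell of half the size.
Let $\omega$ be the set of centers, write $\Exp$ for the expectation over
$\omega$, and define
\[
h_\omega(x)=h(x)+\Lambda\sum_{c\in\omega}(\ell-|x-c|)_+ .
\]
The symbols $\psi_i$ and $U_i$ continue to refer to $h$. Inside the disc
$|x-c|<\ell$, a vortex acquires an additional velocity of size $\Lambda$ around
$c$. This velocity is tangent to the rim of the disc, so that the normal
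velocity $U_i\cdot n$ is continuous there. By the area formula, almost every
orbit avoids the centers and crosses the rims transversally, finitely often in
bounded time. This defines a $\mu$-preserving flow $\Phi^\omega_t$. Along its
orbits $H_h$ changes by $O(\Lambda\ell)=o(1)$, and so all the orbits considered
below stay in $M_4$.

We have $\|h_\omega-h\|_{W^{1,p}}\le C\Lambda\delta^{2/p}$. Ambrosio's theorem
\cite{Ambrosio} states that a bounded, divergence-free vector field of bounded
variation has a unique measure-preserving flow, which is the limit in measure
of the flows of uniformly bounded, smooth, divergence-free $L^1$ approximations.
We apply it with $G$ cut off near the origin and $h_\omega$ mollified. It follows
that, for small $\delta$, (\ref{robust}) holds for every $\Phi^\omega$.

A {\em capture} is a maximal time interval, of length at least $t_*$, during
which a vortex stays in one disc. An orbit segment is {\em free} if it contains
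no stay of length $t_*$ by any vortex. The {\em rate} of a class of captures is
the mean number of them, over $\mu$ and $\omega$, that begin in a unit time
interval. For captures of bounded duration it equals the mean number that end
in such an interval, by stationarity.

The first estimate says that a capture cannot be predicted from the other
seamounts.

\head{Lemma 3.} {\em Let $\B(\omega)\subset M_3$ depend measurably on $\omega$.
Consider the captures of a given vortex whose entry state lies in
$\B(\omega\setminus c)$, where $c$ is the center of the capturing disc. Their
rate is at most
\[
C\theta\,[\Exp\,\mu(\B(\omega))]^{1/2}+o(1),
\]
uniformly in $\B$. The same bound holds for the rate at which captures end with
exit state in $\B(\omega\setminus c)$.}

\pf Call the vortex $j$, and write $\psi(t,x)$ for $\psi_j$ along the orbit.
While the vortex is in the disc, the quantity
\begin{equation}\label{Theta}
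\Theta=\psi(t,z_j)-\psi(t,c)+\Lambda(\ell-|z_j-c|)
\end{equation}
satisfies $\dot\Theta=\partial_t\psi(t,z_j)-\partial_t\psi(t,c)$. Here
$\partial_t\psi$ arises only from the motion of the other vortices. At the entry
state define
\[
D=1+\sum_i|U_i|+\Lambda\sum_{i\ne j}{\bf 1}\{\dist(z_i,\omega)\le2\ell\}.
\]
This quantity is unchanged when $c$ is deleted, and
$\Exp\int_{M_3}D^2d\mu\le C$ because $\Lambda\delta\le1$ and $p>2$. For a time
$t_*$ after entry we have $|\nabla\partial_t\psi|\le CD$ on the disc.

During that time a captured vortex goes around $c$, and so it crosses the ray
leading to the point of the rim where $\psi$ was largest at entry. Since
$\Lambda>|\nabla\psi|$, the right side of (\ref{Theta}) decreases outward along
every ray. Therefore, at the moment of entry,
\[
\max_{\rm rim}\psi-\psi(z_j)\le C\ell Dt_*\le C\ell^2D/\Lambda .
\]
Apply the inequality $(k')^2\le2k\,\|k''\|_\infty$ to the nonnegative function
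$k=\max_{\rm rim}\psi-\psi$ of the polar angle $\alpha$. At the entry point
$|k'|=\ell|U_j\cdot n|$, and $\|k''\|_\infty\le\ell|U_j|+C_h\ell^2$. Hence, if
$|U_j|\ge C_h\ell$, capture requires that
\[
(U_j\cdot n)^2\le C|U_j|\,\ell D/\Lambda .
\]
The integral of $\ell|U_j\cdot n|\,d\alpha$ over the directions $n=n(\alpha)$
satisfying this condition is at most $C\ell^2D/\Lambda$.

The flux of $\mu$ through the rim is
$\ell|U_j\cdot n|\,d\alpha\prod_{i\ne j}dz_i$. We integrate it over the center
$c$ in one cell, whose density is at most $2L^{-2}$, and replace the variable
$c$ by $z_j=c+\ell n$. That cell contributes at most
\[
C\theta\;\Exp\Big[\int_{z_j\in{\rm cell}}D\,{\bf 1}_{\B(\omega)}\,d\mu
\ \Big|\ \mbox{the cell is empty}\Big].
\]
Removing the conditioning costs a factor $2$. We then sum over cells and use the
Cauchy--Schwarz inequality. The states with $|U_j|<C_h\ell$ contribute at most
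$C_h\delta^2\mu(M_3\cap\{|U_j|<C_h\ell\})=o(1)$. The same proof applies with
time reversed. \hfill$\Box$
\vspace{.1in}

The second estimate shows that the jumps in (\ref{jumpset}) occur. Given
$u_0>0$, call a capture of vortex $j$ {\em useful} if it lasts at most $S+1$, its
entry and exit states lie in $M_1\cap\{|U_j|\ge u_0\}$, and the values of
$\varphi$ at these two states differ by more than $\eta$.

\head{Lemma 4.} {\em If $m>0$, there is $u_0>0$ such that, with the parameters
chosen in the order stated, useful captures have rate at least
$\theta m/(S+1)$.}

\pf The set (\ref{jumpset}) is open and bounded. Choose an open subset $\Ex'$,
with compact closure in it, of measure greater than $0.9\,m$. Choose $u_0$ so
that $\rho\ge2u_0$ on $\Ex'$.

For a state with vortex $j$ in the disc about $c$, put $y=(z_j-c)/\ell$ and
$\gamma=\nabla\psi(t,c)$, and let $\hat z$ be the state with $z_j$ replaced by $c$.
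Then $|\gamma|=s(\hat z)$ and
\[
\Theta/\ell=\gamma\cdot y+\Lambda(1-|y|)+O(\ell).
\]
Apart from the error term, the level curve $\Theta/\ell=\rho$ is an ellipse of
eccentricity $|\gamma|/\Lambda$ with focus $c$. It lies inside the disc exactly
when $\rho>|\gamma|$. The area between neighboring ellipses is
$2\pi\ell^2\Lambda^{-1}(1+O(\Lambda^{-1}))\,d\rho$ for bounded $\rho$. The centers
have mean density $1/(2L^2)$. Consequently, the set $K(\omega)$ of these states
for which $(\hat z,\Theta/\ell)\in\Ex'$ satisfies $\Exp\,\mu(K)\ge2\theta m$.

Follow an orbit from $K$, in either time direction, until vortex $j$ leaves the
disc, or $\Theta/\ell$ changes by $1$, or a time $S+1$ elapses. Until then
$1-|y|=O(\Lambda^{-1})$, so that $z_j$ lies in a set of total area $O(\theta)$.
By invariance of $\mu$,
\[
\int_K\int\sum_{i\ne j}|\nabla(h_\omega-h)(z_i(t))|\,dt\,d\mu
\le C_h\,\theta\Lambda\delta^2 .
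\]
For small $\delta$ the time integral is therefore at most $\delta$, except on a
set of measure $\theta m$. On the rest of $K$, Gronwall's inequality shows that
the orbit stays within $O(\delta)$ of $Y^t\hat z$.

On these orbits $\dot\Theta/\ell=\dot\gamma\cdot y+O(\ell)$. Moreover
$\dot\gamma$ differs by $O(\delta)$ in $L^1(dt)$ from the corresponding function
along $Y^t\hat z$, which is bounded in $C^1$. The equation of motion gives
\[
y=\frac y{|y|}+O(\Lambda^{-1}),\qquad
\frac y{|y|}=\frac{\ell}{\Lambda}\,\dot y^\perp+O(\Lambda^{-1}).
\]
An integration by parts now shows that $\Theta/\ell$ stays within
$O(\Lambda^{-1})$ of its initial value $\rho$.

The vortex cannot reach the rim while $\Theta/\ell>|\gamma|+C_h\ell$. By the ray
argument of Lemma 3, it cannot complete a revolution in the disc while
$\Theta/\ell<|\gamma|-C_h\ell$. The crossings at $t^\pm$ are uniformly transversal
on $\Ex'$. Hence the entry and exit times and states are as close as we please to
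$t^-,t^+$ and $z^-,z^+$, and the capture is useful.

Useful captures thus occupy a fraction at least $\theta m$ of the time, and each
lasts at most $S+1$. \hfill$\Box$

\head{3.3 Motion between captures.}
To use Lemma 3 we must know that deleting the capturing seamount does not alter
the recent past. This requires a description of free orbits. For
$s<\Lambda$ let $a(s)=\pi\sqrt{1-e^2}/(1+e)^2$, where $e=s/\Lambda$. In a uniform
current of speed $s$, the closed streamlines over one seamount fill the area
$\ell^2a(s)$. Define the {\em effective system}
\begin{equation}\label{effective}
\dot z_i=\V(U_i(z)),\qquad \V(U)=\frac{U}{1-\frac12\delta^2a(|U|)} .
\end{equation}
It conserves $H_h$. In the relevant range the map $\V$ is Lipschitz, and away
from $0$ it is smooth with invertible derivative.

\head{Lemma 5.} {\em Fix $\Lambda,\delta$ and positive $T,\beta$. The set of
$(z,\omega)$, $z\in M_2$, whose orbit is free on $[0,T]$ and there departs by
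more than $\beta$ from the effective orbit of $z$, has measure $o(1)$. The same
holds on $[-T,0]$.}

\pf Consider first a vortex on an open streamline in a constant current $U$ that
is not parallel to a lattice vector. It leaves each disc on the straight line
along which it entered. Compare its transit time with the time needed to
traverse the chord at speed $|U|$. Flux multiplied by transit time is area.
Hence the difference of these times, integrated over the impact parameter, is
$-\ell^2a(|U|)/|U|$.

The differences contributed by distinct cells are independent, and they are
bounded after rescaling lengths and times by $L$. The line is equidistributed
modulo the cell lattice. By the law of large numbers, the mean velocity over a
time $KL$ tends to $\V(U)$ in probability as $K\to\infty$.

Now let $z(t)$ be the true orbit, and set
\[
\xi_K={\bf 1}\{\mbox{free on }[0,KL]\}\,
\sum_i\Big|\frac{z_i(KL)-z_i(0)}{KL}-\V(U_i(z(0)))\Big| .
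\]
Fix $K$, rescale by $L$, and let $L\to0$. The positions of the vortices within
their cells become uniform and independent of the macroscopic state. Apart from
a null set of grazing orbits, each rescaled path converges to the path in the
constant current $U_i(z(0))$. Closed streamlines give segments that are not free,
and almost every $U_i$ has an irrational direction. Therefore
$\lim_K\limsup_L\Exp\int_{M_3}\xi_K\,d\mu=0$.

Divide $[0,T]$ into blocks of length $KL$ and use the invariance of $\mu$. On free
orbits, $\sup_t|z_i(t)-z_i(0)-\int_0^t\V(U_i)\,dt'|$ then tends to zero in
measure. Gronwall's inequality completes the proof. \hfill$\Box$

\head{Lemma 6.} {\em Fix $\Lambda,\delta$ and a large integer $n$. For a residual
set of topographies in a small $C^n$ neighborhood of $h$, almost every effective
orbit starting in $M_2$ satisfies $z_i(t)\ne z_k(0)$ for all $i,k$ and all
$t\ne0$.}

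\pf We use parametric transversality \cite{Smale}. If a sufficiently smooth map
depends on a parameter in a separable Banach space, then for a residual set of
parameters it is a submersion at every zero at which the map including the
parameter is a submersion. For finite-dimensional parameters the same holds
almost everywhere, by Sard's theorem.

Generically each set $\{U_i=0\}$ has codimension two. The effective flow is
Lipschitz, so that almost every orbit avoids these sets and has
$\det G''(z_i-z_l)\ne0$ for all $i\ne l$ at almost every time. On the orbits
avoiding these sets, consider the maps
\[
(t',t)\mapsto z_i(t)-z_k(t')\quad(0<t'<t),\qquad t\mapsto z_i(t)-z_k(0),
\]
with the topography and the initial state as parameters. We fix a generic
topography, and an initial state outside a null set, so that the transversality
conclusion holds for all of these maps.

Call $t>0$ bad if $z_i(t)=z_k(0)$, or if $z_i(t)=z_k(t')$ for some $0<t'<t$ with
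parallel velocities. Suppose there is a bad time. Short simultaneous arcs of the
vortex paths are simple and disjoint, and so there is a first bad time $\tau$,
with corresponding $i,k$ and $t'<\tau$. All earlier intersections are
transversal. Hence, on a short interval $J=(\tau-\beta,\tau)$ lying after $t'$,
and outside a discrete set of times, each vortex occupies a point that is
visited only once during $[0,\tau]$.

We claim that some variation $\tilde h$ of the topography, supported near such a
point, displaces $z_i(\tau)$ normally to its path. Let $(\pi_l(t))$ solve the
adjoint linearized equation, where $\pi_i(\tau)$ is the unit normal and
$\pi_l(\tau)=0$ for $l\ne i$. Put $w_l=D\V(U_l)^T\pi_l$. A variation on the path
of vortex $l$ produces the normal displacement
$\int w_l\cdot\nabla^\perp\tilde h(z_l)\,dt$.

If this always vanishes, then $w_l=\lambda_l\dot z_l^\perp$, with $\lambda_l$
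locally constant off the discrete set. By continuity $\lambda_l$ is constant on
$J$, and so $\pi_l=0$ on $J$ for every $l\ne i$. The adjoint equation for such a
$\pi_l$ then reads $(\partial U_i/\partial z_l)^Tw_i=0$. Since $w_i\ne0$, this
forces $\det G''(z_i-z_l)=0$ on $J$, which has been excluded. The claim follows.

This variation does not move $z_k(t')$, and variation of $t$ supplies the
tangential direction. Thus the map including parameters is a submersion at this
zero. The map with parameters fixed is not, which is a contradiction. Negative
times are treated in the same way. \hfill$\Box$

\head{3.4 Proof of Theorem 1.}
We may assume that $m>0$. The measure $m$ is lower semicontinuous under $C^n$
perturbations of $h$, and robustness is an open condition. The preceding proofs
use only finitely many derivatives of $h$. At the cost of a factor $2$ in $m$,
we may therefore assume that the conclusion of Lemma 6 holds for all of the
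countably many pairs $(\Lambda,\delta)$. Set
\[
\kappa=(\epsilon/\eta)^{2/3},\qquad T=\kappa/\theta ,
\]
and take $\delta$ so small that $\delta^2\le\kappa$ and $T\ge2(S+1)$. Choose
$t_1>0$, independent of $L$, so that in a time $t_1$ the vector $U_j$ changes by
less than $u_0/100$ along any orbit, and no vortex moves more than a quarter of
the minimal separation.

For $t\in[0,T]$, let $\B_t(\omega)$ consist of those $z\in M_2$ for which at least
one of the following holds:
\begin{enumerate}
\item[(a)] the orbit of $z$ is not free on $[-T,0]$;
\item[(b)] some vortex comes within $2\ell$ of the point $z_j$ during
$[-T,-t_1]$;
\item[(c)] $|\varphi(\Phi^\omega_{-t}z)-\varphi(z)|>\eta/3$.
\end{enumerate}
In case (a), either a vortex is in a disc at time $-T$ or a capture begins during
$[-T,0]$. By Lemma 3 with $\B=M_3$, this has measure at most
$C(\delta^2+\theta T)+o(1)$. By Lemmas 5 and 6, case (b) without (a) has measure
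$o(1)$. By (\ref{robust}), case (c) has measure at most $3\epsilon/\eta$. Hence,
uniformly in $t$,
\begin{equation}\label{small}
\Exp\,\mu(\B_t(\omega))\le C\kappa+o(1).
\end{equation}

Consider a useful capture by the disc about $c$ whose entry state $z$ is not in
$\B_t(\omega\setminus c)$. We claim that the backward orbit of $z$ for
$\omega\setminus c$ stays outside that disc for a time $T$. By (b), it suffices to
consider vortex $j$ on $[-t_1,0)$. While it remains in the emptied cell,
$|z_j-c|^2$ is strictly convex in time for small $L$, and so the vortex leaves
the cell without returning to the disc. Outside the discs its coordinate in the
direction $-U_j(z)$ increases as time runs backward. This coordinate gains at
least $L/C$ before each new disc is reached and loses at most $2\delta L$ at
each disc. The claim follows for small $\delta$.

The backward orbits for $\omega$ and $\omega\setminus c$ therefore coincide on
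$[-T,0]$. In particular, neither (a) nor (c) holds for the true orbit. The same
reasoning applies to the forward orbit of the exit state, with time-reversed
sets $\B'_t$.

Now count the useful captures $[t_{\rm in},t_{\rm out}]\subset[0,T]$. By Lemma 4
their mean number is at least $\kappa m/(2S+2)$. Discard those whose entry state
lies in $\B_{t_{\rm in}}(\omega\setminus c)$ or whose exit state lies in
$\B'_{T-t_{\rm out}}(\omega\setminus c)$. By stationarity, Lemma 3 and
(\ref{small}), the mean number discarded is at most $C\kappa^{3/2}+o(1)$.

If a capture remains, the orbit is free on $[0,t_{\rm in}]$ and on
$[t_{\rm out},T]$. Thus at most one capture remains on each orbit. Such an orbit
satisfies $|\varphi(\Phi^\omega_Tz)-\varphi(z)|>\eta/3$, and by (\ref{robust})
these orbits have measure at most $3\epsilon/\eta=3\kappa^{3/2}$. Letting $L\to0$
we obtain $\kappa m\le C\kappa^{3/2}$, which is the required bound.
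\hfill$\Box$

%==========================================================================
\section{Ergodicity}

\noindent{\bf 4.1 Functions invariant under capture.}
We first show that the flow and the captures together leave no invariant other
than the component of the energy surface.

\head{Lemma 7.} {\em For a residual set of $h\in C^\infty(\X)$ the following
holds. Let $f\in L^\infty(\mu)$ be invariant under $\Phi^h$, and suppose that
$f(z^+)=f(z^-)$ almost everywhere on $\Ex(h)$, for every $j$ and $A$. Then
$R_hf=f$.}

\pf Define
\[
k_{ij}=U_j\cdot G''(z_j-z_i)U_i\quad(i\ne j),\qquad
k_j=\sum_{i\ne j}\Gamma_ik_{ij},
\]
and let $\Omega'$ be the open set where none of these functions vanishes. A
direct calculation gives $|\det(U_j,X_iU_j)|=\Gamma_i|k_{ij}|$ and
$|\det(U_j,Y_jU_j)|=|k_j|$.

{\em Step 1: $Y_jf=0$ in $\Omega'$, in the sense of distributions.} Let
$y\in\Omega'$ and write $U(t)=U_j(Y^ty)$. For small $t>0$, locally uniformly in
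$y$, the vectors $U(0)$ and $U(t)$ are independent. Choose $A\in SL_2(\R)$ so
that $AU(0)$ and $AU(t)$ are orthogonal and have a common length $\rho$. In the
basis $U(0),U(t)$, the curve $\beta\mapsto U(\beta t)$, $0\le\beta\le1$, is within
$O(t)$ in $C^1$ of the chord from $(1,0)$ to $(0,1)$. Hence $y$ and $Y^ty$ are the
ends $z^-$ and $z^+$ of elements of $\Ex(h)$.

Keep $y$ fixed and vary $A$. The exit time $t$ is determined by
$|AU(t)|=|AU(0)|$, and it has nonzero differential in $A$ because the two vectors
are independent. By Fubini's theorem, $f(Y^ty)=f(y)$ for almost all $y$ and almost
all small $t$.

{\em Step 2: $f$ is locally a function of $H_h$ in $\Omega'$.} Since $Xf=0$, we
have $X_jf=0$, and therefore $[X_1,X_j]f=0$. The bracket is
$(X_1U_j)\cdot\nabla_{z_j}-(X_jU_1)\cdot\nabla_{z_1}$. Because $k_{1j}\ne0$, the
$2N-1$ fields $X_1,\dots,X_N,[X_1,X_2],\dots,[X_1,X_N]$ are independent. They span
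the tangent space of the energy surface.

The flow carries this conclusion to the complement of the closed set $Z$ of
points whose entire orbit misses $\Omega'$.

{\em Step 3: generically, $Z$ lies in a countable union of submanifolds of
codimension at least two.} On an orbit in $Z$, one of the finitely many functions
$F\in\{k_{ij},k_j\}$ vanishes on a time interval. Thus $Z$ is covered by the
images, at rational times, of the sets $\{F=XF=0\}$.

Write $F=U_j\cdot w$, where $w=\sum_{i\ne j}c_iG''(z_j-z_i)U_i$ and some
$c_i\ne0$. In the space of $2$-jets of $h$ at $N$ distinct points, the vectors
$U_1,\dots,U_N$ and the Hessians $h''(z_i)$ are independent coordinates. The set
$\{U_j=0\}$ has codimension two. The set $\{w=0\}$ has codimension at least two:
it imposes two conditions on $U_i$ where $G''(z_j-z_i)$ is invertible, and at
least one over the proper analytic set where it is not.

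Off these two sets, $(F,XF)$ is a submersion. Indeed, $F$ has gradient $w$ in
$U_j$ and does not involve $h''$, while $XF$ depends on $h''(z_j)$ through the
nontrivial term $w\cdot(h''(z_j)U_j)^\perp$. The multijet transversality theorem
\cite{GG} now gives the assertion.

For almost every $e$, the surface $\{H_h=e\}$ is regular and meets $Z$ in a
closed set of zero $(2N-2)$-dimensional measure. Such a set disconnects no
component of the surface. Hence $f$ is almost everywhere constant on each
component. Near a regular value, the components of a thin shell are products of
components of the surface with an interval. Therefore $R_hf=f$. \hfill$\Box$

\head{4.2 Smooth topographies.}
We now combine Theorem 1 with a minimization over nearby topographies.

\head{Theorem 2.} {\em Fix $N\ge2$, positive circulations, $g\in C_c(\Omega)$ and
$\epsilon>0$. There is an open dense subset of $W^{1,p}$ such that
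\[
\|P_hg-R_hg\|<\epsilon
\]
for every $h\in\G_0$ in that subset, and in particular for every smooth $h$ in
it.}

\pf Normalize so that $|g|\le1$. By (\ref{defect}) and Lemma 2, if the inequality
holds at a smooth $h$, then it holds near $h$. It suffices to find such smooth $h$
arbitrarily near each $h_0$ satisfying Lemma 7. Let
\[
\lambda=\liminf_{h\to h_0,\ h\ {\rm smooth}}\|P_hg\|^2 ,
\]
and choose smooth $h_n\to h_0$ with $\|P_{h_n}g\|^2\to\lambda$. By (\ref{defect})
and Lemma 2 again, we need only prove that $\lambda\le\|R_{h_0}g\|^2$.

Choose $T_n$ so that $\varphi_n=\A^{h_n}_{T_n}g$ is within $1/n$ of $P_{h_n}g$.
These functions are continuous and bounded by $1$, and they are supported in a
fixed compact set. For smooth $h'$ in a sufficiently small neighborhood of $h_n$,
the function $\A^{h'}_{T_n}g$ is within $1/n$ of $\varphi_n$. By the definition of
$\lambda$,
\[
\|\A^{h'}_{T_n}g-P_{h'}g\|^2=\|\A^{h'}_{T_n}g\|^2-\|P_{h'}g\|^2\longrightarrow0
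\]
as $n\to\infty$, uniformly over these $h'$. Thus $\varphi_n$ is close to an
invariant function of each such $\Phi^{h'}$. In other words, $\varphi_n$ is
$\epsilon_n$-robust at $h_n$, with $\epsilon_n\to0$.

Pass to a subsequence for which $\varphi_n\to f$ weakly-$*$ in $L^\infty$. Then
$\int fg\,d\mu=\lambda$ and $\|f\|^2\le\lambda$. By Lemma 1, $f$ is invariant
under $\Phi^{h_0}$. We next show that it is invariant under captures.

Fix $j$, $A$ and $0\le\chi\in C_c(\Ex(h_0))$, and choose $S$ larger than $t^+-t^-$
on the support of $\chi$. Quantities with subscript $n$ refer to $h_n$, including
$n=0$. Let $\Ex_n$ be the part of $\Ex(h_n)$ where $t^+_n-t^-_n<S$. Theorem 1
gives
\begin{equation}\label{limitjump}
\int_{\Ex_n}\chi\,[\varphi_n(z_n^+)-\varphi_n(z_n^-)]\,d\mu\,d\rho
\longrightarrow0 .
\end{equation}
The change of variables $(z,\rho)=(Y_n^{-t}y,s_n(y))$ has Jacobian
$|Y_ns_n(y)|$. Hence the image of $\chi\,d\mu\,d\rho$ under $z_n^+$ has the density
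\[
w_n(y)=|Y_ns_n(y)|\int_0^S
\big[\chi\,{\bf 1}_{\Ex_n}{\bf 1}\{t_n^+=t\}\big](Y_n^{-t}y,s_n(y))\,dt .
\]

Along a subsequence, the orbits of $Y_n$ converge to those of $Y_0$ for almost
every initial state, and $\nabla h_n\to\nabla h_0$ almost everywhere with a
majorant in $L^p$. Since $z_j$ is fixed along these orbits, $s_n$ converges
uniformly along them. For the same reason $Y_ns_n$ involves only first
derivatives of $h_n$, and so it converges almost everywhere with a locally
integrable majorant.

Transversality of the limiting crossings gives $t_n^\pm\to t_0^\pm$ almost
everywhere on the support of $\chi$. Consequently $\int w_n\to\int w_0$, and
$\limsup w_n\le w_0$ almost everywhere. By dominated convergence
$\int(w_n-w_0)_+\to0$, and hence $w_n\to w_0$ in $L^1$. The same argument applies
to $z_n^-$. We may therefore pass to the limit in (\ref{limitjump}), and we find
that $f(z^+)=f(z^-)$ almost everywhere on $\Ex(h_0)$.

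Lemma 7 yields $R_{h_0}f=f$. Therefore
\[
\lambda=\int f\,R_{h_0}g\,d\mu\le\lambda^{1/2}\|R_{h_0}g\| ,
\]
which completes the proof. \hfill$\Box$

\head{4.3 Generic topographies.}
The exact result follows by taking a countable intersection.

\head{Theorem 3.} {\em There is a dense $G_\delta$ set $\G\subset W^{1,p}(\X)$
with the following property. For every $h\in\G$, every $N\ge2$ and all positive
rational circulations, the system (\ref{motion}) has a unique flow, and for every
$g\in L^1(\mu)$,}
\[
\lim_{T\to\infty}\frac1T\int_0^Tg(\Phi^h_tz)\,dt=R_hg(z)
\qquad\mbox{\em for almost every }z .
\]

\pf Intersect the sets provided by Lemma 1 and Theorem 2 over all $N$, all
rational circulations, all rational $\epsilon>0$, and countable families of
$g\in C_c(\Omega)$ that are dense in $L^2$. On the intersection $P_h=R_h$, and
Birkhoff's theorem gives the assertion. \hfill$\Box$
\vspace{.1in}

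Any other countable collection of positive circulations can be included in the
same way.

%==========================================================================
\section{Relaxation to most probable flows}

\noindent{\bf 5.1 The microcanonical principle.}
We now take $\Gamma_j=1/N$, and write $Q_N=N^{-1}\sum\delta_{z_j}$ and $H=H_h$. A
macrostate is a probability density $q$ on $\X$. Its energy and information are
\[
\Hq(q)=\frac12\int q\,(G*q)\,dx+\int hq\,dx,\qquad I(q)=\int q\log q\,dx .
\]
Both functionals are strictly convex. The most probable flows of energy $E$ form
the set
\[
\E^E=\arg\min\{I(q):\ \Hq(q)=E\},
\]
and we denote the minimum by $I_E$. This is the microcanonical principle of
\cite{EHT} for a Poisson prior distribution and unit circulation. Below, $\dist$
is a bounded metric for the weak convergence of probability measures.

\head{Theorem 4.} {\em Let $h\in\G$, and let $q_0$ be any smooth, positive
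macrostate with $E\doteq\Hq(q_0)>\inf\Hq$. Place the $N$ vortices initially at
independent points with density $q_0$. Then
\[
\lim_{T\to\infty}\frac1T\int_0^T\dist(Q_N(t),\E^E)\,dt
\]
exists almost surely, and it tends to $0$ in probability as $N\to\infty$.}
\vspace{.1in}

Theorem 3 reduces this to an estimate of a microcanonical average. The usual
estimates for shells of fixed width do not suffice, for two reasons. The initial
energies lie in a window that shrinks with $N$. Also, the initial states are in
general exponentially atypical, so we must show that their components contain
enough states of nearly maximal entropy.

\head{5.2 Static estimates.}
Write $\log^+$ for the positive part of the logarithm, and $|x|$ for the distance
from $0$ in $\X$. For small $\beta>0$ the kernel
$G_\beta=G-\frac1{2\pi}\log^+(\beta/|x|)$ is continuous. Let $\Hq_\beta$ be the
corresponding energy, which is weakly continuous on probability measures.

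On a sublevel set of $I$, the potentials $\log^+(1/|x|)*q$ are uniformly bounded,
by Young's inequality, and the densities $q$ are uniformly integrable. Splitting
$q$ at a large height, we see that $\Hq_\beta\to\Hq$ uniformly on such a set.
Sublevel sets of $I$ are weakly compact, and so $\E^E$ is compact and nonempty.

\head{Lemma 8.} {\em For each $\eta>0$ there are $c,d>0$ such that the set
\[
F_N=\{z:\ |H(z)-E|\le d,\ \dist(Q_N,\E^E)\ge\eta\}
\]
satisfies $\mu(F_N)\le e^{-N(I_E+c)}$ for large $N$.}

\pf By the compactness just noted, there are $c>0$ and $0<d<1$ such that, for all
small $\beta$, we have $I\ge I_E+2c$ on the closed set
\[
\{q:\ |\Hq_\beta(q)-E|\le3d,\ \dist(q,\E^E)\ge\eta\}.
\]
By Sanov's theorem \cite{DZ}, $Q_N$ lies in this set with $\mu$-probability at
most $e^{-N(I_E+2c)+o(N)}$. It remains to control
\[
W=N^{-2}\sum_{i<j}\log^+(\beta/|z_i-z_j|).
\]

Divide $\X$ into squares of side $\beta$, with $1/\beta$ an integer. If
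$H\le E+1$ and $N$ is large, then every $3\times3$ block of squares contains at
most $\alpha N$ vortices, where $\alpha=C|\log\beta|^{-1/2}$. Condition on an
assignment of vortices to squares having this property. Only pairs in equal or
adjacent squares contribute to $W$. They form a graph of degree at most
$\alpha N$, whose edges split into $k=\lceil2\alpha N\rceil$ matchings.

The pairs in one matching are independent, and $\max(1,\beta/|z_i-z_j|)$ has
conditional mean at most $C$. By H\"older's inequality, $\exp(N^2W/k)$ has
conditional mean at most $C^N$. Hence
\[
\mu\{H\le E+1,\ W\ge d\}\le C^Ne^{-dN^2/k},
\]
which is negligible when $\beta$ is small. \hfill$\Box$

\head{Lemma 9.} {\em Under $q_0^{\otimes N}$ the law of $H$ is absolutely
continuous. If the sets $J_N\subset\R$ have Lebesgue measure $o(N^{-2})$, then the
probability that $H\in J_N$ tends to zero.}

\pf Given $z_3,\dots,z_N$, we have $H=N^{-2}G(z_1-z_2)+u(z_1)+u(z_2)$ for some
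real function $u$. Let $0\le\chi(z_1,z_2)\le1$ be smooth, with compact support in
the set where $z_1\ne z_2$ and $\det G''(z_1-z_2)\ne0$. H\"ormander's theorem
\cite{Hormander} states that an oscillatory integral operator in two dimensions,
with smooth compactly supported amplitude and nondegenerate mixed Hessian of
the phase, has $L^2$ norm $O((1+|\xi|)^{-1})$ at frequency $\xi$. Hence
\[
\Big|\int e^{i\xi H}\chi\,q_0^{\otimes N}d\mu\Big|\le C_\chi(1+|\xi|/N^2)^{-1}.
\]
The image of $\chi\,q_0^{\otimes N}d\mu$ under $H$ therefore has a density of $L^2$
norm at most $C_\chi N$. It gives $J_N$ mass at most $C_\chi N|J_N|^{1/2}$.
Finally, $\int(1-\chi)\,q_0\otimes q_0$ can be made arbitrarily small.
\hfill$\Box$

\head{5.3 Proof of Theorem 4.}
Fix $\eta>0$, take $c,d,F_N$ from Lemma 8, and put $\epsilon=c/6$. The energy is
conserved and tends to $E$ in probability. By Theorem 3, it suffices to show that
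$R_h{\bf 1}_{F_N}\to0$ in probability under $q_0^{\otimes N}$.

{\em Step 1: a reference macrostate.} Let $\bar q\in\E^E$. Mixing $\bar q$ with a
small multiple of a smooth density of lower energy lowers $\Hq$. Adding $\pm u$,
where $u\ne0$ is small and bounded, has mean zero, and is supported where $\bar q$
is bounded below, raises $\Hq$ for one choice of sign. Smooth these two densities
by the heat kernel and take a convex combination. This gives a smooth, positive
$q_1$ with $\Hq(q_1)=E$ and $I(q_1)\le I_E+\epsilon$.

For $k=0,1$ the function $G*q_k+h$ is not constant, since $q_k$ does not minimize
$\Hq$. Choose a smooth vector field $v_k$ on $\X$ with
$\int q_k\,v_k\cdot\nabla(G*q_k+h)\,dx=2$. Let $\sigma^k_t$ be its flow, acting on
densities by push-forward and on configurations pointwise. Choose $\tau>0$ so
that, for $0<|t|\le\tau$, the Jacobian of $\sigma^k_t$ on $\X$ is at least
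$e^{-\epsilon}$ and
\[
3/2\le t^{-1}[\Hq(\sigma^k_tq_k)-E]\le5/2 .
\]

{\em Step 2: typical configurations.} We claim that there are configurations
$z^*$, depending on $N$, such that for $k=0,1$ a sample $z$ from $q_k^{\otimes N}$
has the following properties with probability tending to one:
\begin{enumerate}
\item[(i)] its points are $N^{-2}$-separated, $|H(z)-E|\le\tau/4$, and
$\prod q_k(z_j)\le e^{N(I(q_k)+\epsilon)}$;
\item[(ii)] $1\le t^{-1}[H(\sigma^k_tz)-H(z)]\le3$ for $0<|t|\le\tau$;
\item[(iii)] $\sigma^k_{-\tau}z$ is joined to $z^*$ by a path in
$\{H<E-\tau/2\}$.
\end{enumerate}
We call such a sample {\em typical for $q_k$}.

Property (i) follows from a union bound and the law of large numbers. For (ii),
the difference quotients of $G(\sigma_t^kx-\sigma_t^kx')$ are bounded and
Lipschitz in $t$, uniformly in $x,x'$. Those of $h(\sigma^k_tx)$ extend
continuously to $t=0$ for almost every $x$, and their supremum is integrable by
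the maximal inequality. Thus the law of large numbers holds uniformly in $t$.

For (iii), sample $z^*$ independently from $\sigma^0_{-\tau}q_0$. Replace the
points of $\sigma^k_{-\tau}z$ by those of $z^*$, one at a time. With high
probability all $2N$ points are $N^{-2}$-separated. Each point can then be moved
while keeping a distance $N^{-3}$ from the others, and $H$ varies by
$O(N^{-1}\log N)$ during each move. After any fixed fraction of the moves, $H$
converges to the energy of the corresponding mixture of the two densities. By
convexity that energy is at most $E-3\tau/2$. The convergence is uniform in the
fraction, because the sums of $G$ and $h$ over initial and final segments of the
samples become monotone in the number of points once constants are added to
make $G$ and $h$ nonnegative. Fubini's theorem then allows us to fix $z^*$.

{\em Step 3: connectedness.} Let $z$ and $z'$ be typical for $q_0$ and $q_1$,
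respectively. Put $e=H(z)$, and let $|e'-e|<\beta<\tau/4$. We claim that some
connected subset of $\{H=e'\}$ meets both of the arcs
\[
\{\sigma^0_tz:\ |t|\le\beta\}\qquad\mbox{and}\qquad\{\sigma^1_tz':\ |t|\le\tau\}.
\]
Form the path that runs from $\sigma^0_\tau z$ to $\sigma^0_{-\tau}z$, then through
$z^*$ to $\sigma^1_{-\tau}z'$, and then to $\sigma^1_\tau z'$. Lift it to
$(\R^2)^N$. Extend it to a continuous map of a square by sliding vortex $N$ along
a straight line onto vortex $N-1$. On the square, $H$ is continuous with values
in $(-\infty,\infty]$.

On the three new sides $H>e'$. Indeed, $H=\infty$ on the side opposite the path.
The other two sides start at energy at least $E+3\tau/4$, and moving one vortex
lowers $H$ by at most $O(N^{-1}\log N)$. By (ii) and (iii), the boundary of the
square thus consists of four consecutive arcs: the first arc above, an arc on
which $H<e'$, the second arc above, and an arc on which $H>e'$.

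A compact subset of a square either contains a continuum joining two given
opposite sides, or is avoided by a path joining the other two. For the set
$\{H=e'\}$ the second alternative contradicts the intermediate value theorem.
This proves the claim.

By (ii), $|H-e|\le3\beta$ on the first arc. Let $K$ be the component containing
$z$ of any open shell whose energy range includes $[e-3\beta,e+3\beta]$. Then, for
every $|e'-e|<\beta$, the set $K$ contains a point $\sigma^1_tz'$ of energy $e'$.

{\em Step 4: the volume of $K$.} For almost every $z'$ the function
$t\mapsto H(\sigma^1_tz')$ is absolutely continuous. The integral of its squared
derivative over $[-\tau,\tau]$ has mean at most $C$, uniformly in $N$. Call $e'$
{\em exceptional for $z'$} if it is attained at some $t$ where the derivative
fails to exist or exceeds $e^{\epsilon N}$ in modulus. The set of exceptional
energies has mean length at most $Ce^{-\epsilon N}$.

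Let $w(e')$ be the probability, under $q_1^{\otimes N}$, that $z'$ is typical and
$e'$ is not exceptional for it. For large $N$ we have $w\ge1/2$ outside a set of
length $Ce^{-\epsilon N}$. The Jacobian bound, property (i), the area formula in
$t$ and Step 3 give
\begin{equation}\label{volume}
\mu(K)\ge\frac{e^{-\epsilon N}}{2\tau}\int\!\!\int_{-\tau}^{\tau}
{\bf 1}_K(\sigma^1_tz')\,dt\,d\mu(z')
\ge\frac{e^{-N(I_E+4\epsilon)}}{2\tau}\int_{e-\beta}^{e+\beta}w(e')\,de' .
\end{equation}

{\em Step 5: conclusion.} Let $\nu$ be the density of the image of
${\bf 1}_{F_N}\mu$ under $H$. By Lemma 8, $\nu\le e^{-N(I_E+5\epsilon)}$ outside a
set of length $e^{-\epsilon N}$.

The level sets of $H$ are null, so that the components of dyadic shells generate
the $\sigma$-algebra defining $R_h$. By martingale convergence, for almost every
$z$,
\[
R_h{\bf 1}_{F_N}(z)=\lim_{n\to\infty}\mu(F_N\cap K_n)/\mu(K_n),
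\]
where $K_n$ is the component containing $z$ of a dyadic shell of width $2^{-n}$.
Almost every $e$ lies in the middle half of its dyadic interval for infinitely
many $n$. For those $n$ we apply (\ref{volume}) with $\beta=2^{-n}/16$. Lebesgue's
differentiation theorem then gives, for almost every typical $z$ with $w(e)>0$,
\[
R_h{\bf 1}_{F_N}(z)\le16\,\tau\,e^{N(I_E+4\epsilon)}\,\frac{\nu(e)}{w(e)} .
\]
Hence $R_h{\bf 1}_{F_N}(z)\le32\,\tau e^{-\epsilon N}$, unless $e=H(z)$ belongs to
a set of length $Ce^{-\epsilon N}$. By Lemma 9, the probability of that exception
tends to zero. \hfill$\Box$
\vspace{.1in}

The proof uses neither uniqueness of the most probable flow nor concavity of the
entropy $-I_E$. Thus, when the canonical and microcanonical ensembles are not
equivalent in the sense of \cite{EHT}, this isolated vortex gas selects the
microcanonical equilibria.

%==========================================================================
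\end{document}
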